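\documentclass[12pt]{amsart}
\usepackage{amssymb}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\supp}{supp}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}
\newcommand{\bb}{\mathbf b}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thrm}{Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[The KMP does not imply the RNP]{The Krein--Milman property does not imply the Radon--Nikod\'ym property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a separable Banach space that has the Krein--Milman property and fails the Radon--Nikod\'ym property. A variant of the construction gives a closed bounded convex subset of $C(\omega^{\omega^\omega})$ with the same two features. With a theorem of Pavlakos and Petrakis, this shows that the two properties are equivalent on the subsets of $C(\alpha)$ if and only if $\alpha<\omega^{\omega^\omega}$.
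\end{abstract}
\maketitle

\section*{Introduction}

The Radon--Nikod\'ym property (RNP) implies the Krein--Milman property (KMP); see \cite{DU}. The question of the converse goes back to Diestel (1973). It has been asked both for Banach spaces and for closed bounded convex sets, and the recent survey \cite{Al} records it as open.

The converse holds for dual spaces \cite{HM}, for Banach lattices \cite{BT}, for spaces isomorphic to their squares \cite{S1}, and for subsets of the positive cone of $L^1$ \cite{AD1}. The most general positive result is the following.

\begin{thrm}[Schachermayer \cite{S2}]
A strongly regular closed bounded convex set with the KMP has the RNP.
\end{thrm}

It was refined by Rosenthal \cite{R} and carried over to other topologies by L\'opez-P\'erez and Medina \cite{LM}. Counterexamples are known in incomplete normed spaces \cite{Lo}. Our starting point is a result on spaces of continuous functions on ordinals.

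\begin{thrm}[Pavlakos--Petrakis {\cite[Theorem 3.3]{PP}}]
For every finite $k$, the KMP and the RNP are equivalent on the closed bounded convex subsets of $C(\omega^{\omega^k})$.
\end{thrm}

These authors ask what happens for infinite exponents. They also report an unpublished example of Odell which shows that their method stops at $C(\omega^{\omega^\omega})$. We prove that the equivalence itself stops there, and that it fails for Banach spaces as well as for sets.

\smallskip
\emph{Theorem \ref{space}.} \textit{There is a separable Banach space that has the KMP and contains a bounded $\delta$-tree. In particular it fails the RNP.}

\smallskip
\emph{Theorem \ref{ordinal}.} \textit{The space $C(\omega^{\omega^\omega})$ contains a closed bounded absolutely convex set that has the KMP and fails the RNP. Hence the two properties are equivalent on the closed bounded convex subsets of $C(\alpha)$ if and only if $\alpha<\omega^{\omega^\omega}$.}

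\smallskip
In Section 1 we put on the dyadic martingales a norm weaker than the variation norm. Suppose that a suitable closed convex set $C$ has no extreme point. At a generic $x\in C$, convex decompositions of $x$ persist approximately at nearby points, so a small perturbation of $x$ can be transferred to the terms of a decomposition. A divergent martingale starting at $x$ provides perturbations that are small in norm but not in variation (Section 3). The norm is designed so that, after being transferred, they can still be detected outside a prescribed small set. They can therefore be piled up on disjoint sets, which produces arbitrarily large variation. For Theorem \ref{ordinal} this is already a contradiction. For Theorem \ref{space} it contradicts a variational choice of $x$, made in Section 2.

Several tools are borrowed. The coding is that of Maurey and Rosenthal \cite{MR}, and the estimates between different weights follow the pattern of Gowers and Maurey \cite{GM}. Special convex combinations come from \cite{AD3,AMT}, and norming sets built on averages of functionals appear in \cite{AM}. The transfinite martingale is Edgar's \cite{Ed}. Interpolation was applied to a set of measures, in connection with the same problem, by Argyros and Deliyanni \cite{AD2}.

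\section*{Preliminaries}

\textit{RNP and KMP.} All spaces are real. A closed bounded convex set has the KMP if each of its closed convex subsets is the closed convex hull of its extreme points. By Lindenstrauss's argument \cite{Li}, it suffices that each non-empty such subset has an extreme point. A space has the KMP if its unit ball has. A $\delta$-tree, $\delta>0$, is a family indexed by the dyadic tree in which each vector is the midpoint of its two successors and is at distance at least $\delta$ from them. A set containing a bounded $\delta$-tree fails the RNP \cite{DU}.

\smallskip
\textit{Dyadic martingales.} Let $\Delta=\{0,1\}^{\mathbb N}$, with its Haar measure. Let $\cF_s$ be the algebra generated by the first $s$ coordinates and $E_s$ its conditional expectation. Put $Q_s=\mathrm{Id}-E_s$, and $P_I=E_b-E_a$ for a finite interval $I=(a,b]$ of integers. We write $\Xi$ for the space of martingales $u=(E_su)_s$ with $E_0u=0$, and $\tau$ for its product topology. A function $f$ is \emph{simple} if it is $\cF_s$-measurable for some $s$. It then acts on $\Xi$ by $f(u)=\int f\,E_su$. Put $|u|_1=\sup_s\|E_su\|_{L^1}$. If this is finite, $u$ is a measure and $|u|_1$ is its variation. For martingales and functions alike, $\supp u=\{i:P_{\{i\}}u\ne0\}$. A \emph{block} is a non-zero martingale with finite support.

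\smallskip
\textit{Schreier families.} $\cS_0$ consists of the subsets of $\mathbb N$ with at most one element, and $\cS_{k+1}$ of the unions $F_1\cup\dots\cup F_r$ with $F_i\in\cS_k$ and $r\le F_1<\dots<F_r$. We use the following facts \cite{AA,AD3,AMT}. The families increase with $k$, are hereditary and spreading, and are compact with Cantor--Bendixson index $\omega^k+1$. A union of successive sets of $\cS_l$ whose minima form a set of $\cS_k$ belongs to $\cS_{k+l}$. For all $k$ and $\eps>0$, every infinite set of integers carries a probability vector with support in $\cS_{k+1}$ which gives mass less than $\eps$ to each set of $\cS_k$.

\smallskip
\textit{Three general theorems.} Ekeland's principle \cite{Ek}: if $\Psi$ is bounded and continuous on a complete metric space, $c>0$ and $x'$ is given, there is $x$ with $\Psi(x)\ge\Psi(x')+c\,d(x,x')$ and $\Psi(y)\le\Psi(x)+c\,d(y,x)$ for all $y$.

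The Jankov--von Neumann theorem \cite{K}: a Borel subset of a product of two Polish spaces has a universally measurable selection over its projection.

The interpolation lemma \cite[Lemma 1]{DFJP}: let $W$ be a bounded absolutely convex subset of a Banach space $X$, and let $Y$ consist of the vectors whose gauges with respect to the sets $2^jW+2^{-j}B_X$, $j\ge1$, are square summable. With the corresponding $\ell_2$-norm, $Y$ is a Banach space and $W\subset B_Y$. The inclusion $\iota:Y\to X$ is bounded, $\iota^{**}$ is injective, and $(\iota^{**})^{-1}(X)=Y$.

\section{Packets and the space $X$}

Each norming functional will come with modifications that vanish on prescribed sets.

\begin{dfn}
A \emph{packet} of depth $\dep f=s$ is a family $f=(f^H)_{H\in\cF_s}$ of simple functions, called its \emph{members}, such that $E_sf^H=0$ and $f^H=0$ on $H$. Put $f^*=\max_H|f^H|$. The \emph{shift} of $f$ by $D\in\cF_s$ is the packet $H\mapsto f^{H\cup D}$. To \emph{lower the depth} is to restrict $H$ to some $\cF_{s'}$ with $s'\le s$.

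We write $f<g$ if $\dep f<\dep g$ and all members of $f$ are $\cF_{\dep g}$-measurable. A \emph{string} is a finite sequence $G=(f_1<\dots<f_r)$. Its depth is $\dep f_1$, its \emph{sum} is the packet $G^H=\sum_if_i^H$ of that depth, and $G^*=\sum_if_i^*$. Strings are shifted termwise. A string is \emph{nearly disjoint} if the sets $\{f_i^*>2^{-i}\}$ are pairwise disjoint. This property passes to shifts and to substrings.

For a class $\cQ$ of packets put $\|u\|_{\cQ}=\sup|f^H(P_Iu)|$, the supremum being over all $f\in\cQ$, $H$ and $I$.
\end{dfn}

Put $\theta_k=1/(1+\log k)$. The numbers $2^{4^j}$, $j\ge1$, are called \emph{weights}, and those with $j$ odd are \emph{roots}. The weight following $m$ is $m^4$, and $\theta_m\ge m^{-1/2}$. Every increasing sequence of weights satisfies $m_i^{-1/2}\le2^{-i}$.

Fix an injection $\sigma$ from the finite sequences $(m_1,w_1,\dots,m_l,w_l)$ of weights and rational-valued blocks into the weights that are not roots, such that the value exceeds $m_l$ and $(\max\supp w_l)^2$. A finite sequence $(m_l,w_l)_l$ is \emph{coded} if $m_1$ is a root and $m_{l+1}=\sigma(m_1,w_1,\dots,m_l,w_l)$ for each $l$. If two coded sequences satisfy $m_l=m'_{l'}$, then $l=l'$ and they agree in all entries preceding $w_l$.

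An \emph{$m$-mean} over $\cQ$ is obtained by lowering the depth of a packet $\frac1r(f_1+\dots+f_r)$, where $f_1<\dots<f_r$ are in $\cQ$ and $m\le r\le\dep f_1$. For a weight $m$, a \emph{packet of weight $m$} over $\cQ$ is the sum of a nearly disjoint string of depth at least $m$ consisting of at most $m$ such means. For a packet $g$, a set $D\in\cF_{\dep g}$ and $w\in\Xi$, define a packet by
\[
[g,D,w]^H=g^H(w)\,g^{H\cup D}-g^{H\cup D}(w)\,g^H .
\]
All its members annihilate $w$.

\begin{dfn}\label{classes}
Let $\cP_0$ consist of the packets $H\mapsto1_{\Delta\setminus H}h$ of any depth $s$, where $h=P_{\{s+1\}}h$ and $|h|\le1$. Put $p_0(u)=\|u\|_{\cP_0}=\sup_i|P_{\{i\}}u|_1$ and $\cA_{-1,k}=\emptyset$. For $n\ge0$ we define successively the following objects.
\begin{enumerate}
\item $\cT_n$ consists of the packets of any weight $m$ over $\cP_n$ or over $\cA_{n-1,m}$. The weight is regarded as part of the data. Put $q_n=\|\cdot\|_{\cT_n}$.
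\item $\cA_{n,k}$, $k\ge1$, consists of the sums of nearly disjoint strings in $\cT_n$ with strictly increasing weights, such that the depths of the terms form a set of $\cS_k$ and at most $k$ of the weights occur in any one coded sequence. Put $\|\cdot\|_{n,k}=\|\cdot\|_{\cA_{n,k}}$.
\item $\cB_n$ is the set of $w$ such that $q_n(w)\le1$ and, for every $j\ge1$, some $\mu$ has $|\mu|_1\le2^j$ and $q_n(w-\mu)\le2^{-j}$.
\item $\cR_n$ consists of the sums $\sum_{i\le r}[g_i,D,c_iw_i]$. Here $(g_i)$ is a nearly disjoint string in $\cT_n$ of depth $s\ge r$, $D\in\cF_s$, the pairs (weight of $g_i$, $w_i$) form a subsequence of a coded sequence, and the $c_i$ are real numbers with $c_iw_i\in\cB_n$.
\item $\cP_{n+1}$ consists of $\cR_n$ and of the \emph{mixtures} $\sum_ic_if_i$, where $(f_i)$ is a string, $f_i\in\cA_{n,k_i}$, and
\begin{equation}\label{coef}
0\le c_i\le\theta_{k_i},\qquad\textstyle\sum_ic_i\le1.
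\end{equation}
\item $\Phi_n(u)=\sup\sum_ic_i\|P_{I_i}u\|_{n,k_i}$, over finitely many successive intervals $I_i$ and numbers satisfying \eqref{coef}. Put $p_{n+1}=\max(\Phi_n,\|\cdot\|_{\cR_n})$.
\end{enumerate}
\end{dfn}

These classes of packets are closed under shifts, under multiplication by numbers in $[-1,1]$, and under omitting terms of the defining sums. Moreover $\cT_n\subset\cA_{n,1}\subset\cP_{n+1}$, and
\[
\|\cdot\|_{\cP_n}\le p_n,\qquad q_n\le\Phi_n,\qquad\theta_k\|\cdot\|_{n,k}\le\Phi_n .
\]
Each mean $\alpha$ used in (1) satisfies $|\alpha^H(u)|\le p_n(u)$, because $1/m\le\theta_m$.

\begin{lem}\label{pieces}
Let $g\in\cT_n$ have weight $m$. There is $S(g)\in\cS_2$ with minimum $\dep g$ such that $|g^H(u)|\le2m^{-1/2}p_n(u)$ whenever $u$ is supported in an interval disjoint from $S(g)$. If $g<g'$, then $S(g)<S(g')$. Also, for every $u$,
\[
|g^H(u)|\le2m^{-1/2}\sup_{I_1<\dots<I_{m^2}}\sum_jp_n(P_{I_j}u).
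\]
\end{lem}

\begin{proof}
Divide the $r$ terms of each mean into $m$ consecutive groups of at most $2r/m$ terms. A group contributes at most $2p_n(u)/(m\theta_m)$ to $g^H(u)$. The groups are separated by at most $m^2$ integers, the first being $\dep g\ge m$, and such a set is in $\cS_2$. Apart from the first, discard the integers $s$ for which all members of $g$ are $\cF_s$-measurable.
\end{proof}

Call a class \emph{tame} if for every $\eps>0$ there is $A$ such that, for each packet $f$ in the class and each $t\in\Delta$, some positive measure $z$ on $\Delta$ of mass at most $A$ satisfies
\begin{equation}\label{tame}
|f^H(t)-f^{H'}(t)|\le z(H\triangle H')+\eps\qquad(H,H'\in\cF_{\dep f}).
\end{equation}
Taking $H'=\Delta$ shows that the members are then uniformly bounded.

\begin{lem}
For each $n$, the classes $\cP_n$, $\cT_n$ and $\bigcup_k\cA_{n,k}$ are tame.
\end{lem}

\begin{proof}
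For $\cP_0$ take the point mass at $t$. Tameness is preserved by lowering depths and by forming combinations with $\sum|c_i|\le1$. It also passes to sums of nearly disjoint strings. Indeed, at a given $t$, the terms other than the first $j$ and one exceptional term contribute at most $2^{1-j}$ to the left side of \eqref{tame}. Fix $j$ large and add the measures belonging to the remaining $j+1$ terms.

It remains to treat $\cR_n$, assuming that $\cT_n$ is tame. Integrate \eqref{tame} against $|\mu|$, with $\mu$ as in the definition of $\cB_n$. This shows that the numbers $g^H(w)$ satisfy an inequality of the form \eqref{tame}, uniformly for $g\in\cT_n$ and $w\in\cB_n$. They are bounded by $1$, and $(H\cup D)\triangle(H'\cup D)\subset H\triangle H'$. By the product rule the packets $[g,D,w]$ form a tame class. Since $[g,D,w]^*\le2g^*$, the argument for nearly disjoint strings applies to their sums.
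\end{proof}

Consequently $p_n$, $q_n$ and all the $\|\cdot\|_{n,k}$ are at most $A_n|\cdot|_1$ for some $A_n\ge1$. Choose $\kappa_n>0$ with $\kappa_nA_n\le2^{-n-2}$ and $\kappa_{n+1}\le\kappa_n/32$, and put
\begin{equation}\label{norm}
\|u\|=\sum_{n\ge0}\kappa_n\bigl(p_n(u)+\tfrac14q_n(u)\bigr),\qquad X=\{u\in\Xi:\|Q_su\|\to0\}.
\end{equation}
The norm is $\tau$-lower semicontinuous and its balls in $\Xi$ are $\tau$-compact. Also $\|P_Iu\|\le\|u\|\le|u|_1$. Thus $X$ is a separable Banach space. Put
\[
W=\{u\in X:|u|_1\le1\},\qquad\cB=\bigcap_{j\ge1}(2^jW+2^{-j}B_X).
\]
Then $W$ is closed and $W\subset\cB\subset3B_X$. The vectors $\frac12(2^s1_H-1)$, where $H$ is an atom of $\cF_s$ and $s\ge0$, form a $(\kappa_0/2)$-tree in $W$.

A class $\cQ$ is \emph{bounded} if $\|\cdot\|_{\cQ}$ is at most a multiple of $\|\cdot\|$. Each of $\cP_n$, $\cT_n$ and $\cA_{n,k}$ is bounded. A subset of $\Xi$ is \emph{absorbed} if for every $\eps>0$ there is $L$ such that each of its elements is within $\eps$ in norm of a measure of variation at most $L$. The $\tau$-closure of $\cB$ is absorbed, and so is the set of all $P_I(u-u')$ with $u,u'\in\cB$.

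\begin{lem}\label{absorbed}
Let $Z$ be absorbed and let $\eps>0$.
\begin{enumerate}
\item The series \eqref{norm} converges uniformly on $Z$.
\item If $\cQ$ is tame and bounded, there is $A$ such that for all $f\in\cQ$ and $u\in Z$ some positive measure $z$ of mass at most $A$ satisfies $|f^H(u)-f^\emptyset(u)|\le z(H)+\eps$ for all $H$.
\item For $u\in Z$ and $B>0$ there is a finite positive measure $\rho$ such that $|h(u)|\le\int|h|\,d\rho+\eps$ for every simple $h$ with $\|h\|_{X^*}\le B$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $u=\mu+e$ with $\|e\|$ small and $|\mu|_1\le L$. For (1) use $\kappa_nA_n\le2^{-n-2}$. For (2) integrate \eqref{tame} against $|\mu|$. For (3) take $\rho=|\mu|$.
\end{proof}

For $\|u\|<\infty$ put
\[
d_n(u)=\lim_{s\to\infty}\sup\{|f^\emptyset(u)|:f\in\cP_n,\ \dep f\ge s\}.
\]
These are $\tau$-Borel seminorms which vanish on $X$. Since shifts are allowed, using all members $f^H$ gives the same value.

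\begin{lem}\label{defect}
If $\|u\|<\infty$ and $d_n(u)=0$ for all $n$, then $u\in X$.
\end{lem}

\begin{proof}
By dominated convergence it suffices to show that $p_n(Q_su)\to0$ and $q_n(Q_su)\to0$ for each $n$. This is clear for $p_0$.

Let $f$ be the sum of a string $(f_i)$ and let $I=(a,b]$ with $a\ge s$. Then $f^H(P_Iu)$ is the sum of at most two numbers $f_i^H(P_Iu)$ and of $(f')^H(u)$. Here $f'$ is the sum of those $f_i$ which have depth at least $a$ and $\cF_b$-measurable members.

For $f\in\cT_n$ the two end terms are at most $p_n(Q_su)$ each, and $f'\in\cP_{n+1}$. For $f\in\cR_n$ they are at most $2q_n(Q_su)$ each, and again $f'\in\cP_{n+1}$. Finally, apply the decomposition to each summand in the definition of $\Phi_n(Q_su)$. The end terms contribute at most $2q_n(Q_su)$ in total, and the packets $f'$ form a mixture of depth at least $s$. As $d_{n+1}(u)=0$, we pass in this way from $p_n$ to $q_n$ and from $q_n$ to $p_{n+1}$.
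\end{proof}

\section{Points at which long averages are small}

In this section and the next, $C$ is a non-empty convex subset of $\cB$ which is closed in $X$. Its $\tau$-closure $\overline C$ in $\Xi$ is compact and metrizable. Put $\Phi=\sum_n\kappa_{n+1}\Phi_n$, so that $\Phi\le\|\cdot\|$.

\begin{lem}\label{point}
Given $\tau$-closed sets $Z_1,Z_2,\ldots\subset\overline C$, there is $x\in C$ such that every $Z_j$ containing $x$ contains a norm neighbourhood of $x$ in $C$, and such that
\begin{equation}\label{ekeland}
\limsup_i\bigl(\Phi(x+u_i)-\Phi(x)-\tfrac14\|u_i\|\bigr)\le0
\end{equation}
for every $\tau$-null sequence $(u_i)$ in $C-x$.
\end{lem}

\begin{proof}
Fix $0<c_0<c_1<\dots<1/4$. Let $\partial_j$ be the norm boundary of $Z_j\cap C$ in $C$. We construct $x_j\in C$ and $\tau$-continuous functions $\chi_j$ on $\overline C$ such that $x_j\notin\partial_j$ for $j\ge1$ and $\Psi_j=\Phi-\chi_j$ satisfies
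\begin{equation}\label{stage}
\Psi_j(y)\le\Psi_j(x_j)+c_j\|y-x_j\|\qquad(y\in C).
\end{equation}
Take $\chi_0=0$ and obtain $x_0$ from Ekeland's principle. If $x_{j-1}\notin\partial_j$, change nothing. Otherwise, given $0<\eps<1$, choose $x'\in C\setminus Z_j$ within $\eps$ of $x_{j-1}$ and so close to it that
\[
\Psi_{j-1}(y)\le\Psi_{j-1}(x')+c_{j-1}\|y-x'\|+\eps\qquad(y\in C).
\]
Let $\chi_j=\chi_{j-1}+\chi$, where $\chi\ge0$ is $\tau$-continuous, $\chi(x')=0$ and $\chi=1$ on $Z_j$. Ekeland's principle gives $x_j$ satisfying \eqref{stage} and $\Psi_j(x_j)\ge\Psi_j(x')+c_j\|x_j-x'\|$. Hence
\[
\chi(x_j)+(c_j-c_{j-1})\|x_j-x'\|\le\eps .
\]
So $x_j\notin Z_j$, and $\|x_j-x_{j-1}\|$ can be made as small as we please.

We may therefore arrange that $x_j\to x$, that $x\notin\partial_j$, and that $|\Psi_j(x)-\Psi_j(x_j)|+\|x-x_j\|\le1/j$ for all $j\ge1$. Since $\chi_j(x+u_i)\to\chi_j(x)$, \eqref{stage} bounds the left side of \eqref{ekeland} by $1/j$ for every $j$.
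\end{proof}

Let $(u_i)$ be a $\tau$-null sequence in $X$. A convex combination $\sum_{i\in F}a_iu_i$ is a \emph{$(k,\eps)$-average} if $F\in\cS_{k+1}$ and there are successive intervals $J_i$, $i\in F$, with $\|u_i-P_{J_i}u_i\|<\eps$ and
\[
\sum\{a_i:J_i\cap S\ne\emptyset\}<\eps\qquad(S\in\cS_k).
\]
Such averages exist with $\min F$ arbitrarily large. Indeed, choose $i_1<i_2<\cdots$ and intervals as required, with $\max J_{i_l}\le i_{l+1}$. Take the probability vector from the Preliminaries on the set of these maxima, delete its first entry and normalize. Both conditions then follow from spreading.

\begin{prop}\label{averages}
Let $x\in C$ satisfy \eqref{ekeland}, let $(u_i)$ be a $\tau$-null sequence in $C-x$, and let $K\ge2$. Then some convex combination $v=\sum_{i\in F}a_iu_i$ with $F\in\cS_{K(K+1)}$ has $\|v\|\le13\theta_K$.
\end{prop}

\begin{proof}
With the supremum over the same systems as for $\Phi_n$, put
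\[
\Gamma_n(u)=\sup\sum_lc_l\bigl(\|P_{I_l}u\|_{n,k_l}-\Phi_n(x)\bigr),\qquad\Gamma=\sum_n\kappa_{n+1}\Gamma_n .
\]
Then $0\le\Gamma_n\le\Phi_n$. Take a system that nearly attains $\Phi_n(x)$, with intervals in $[1,s]$ and $s$ large. Take a second system $(c_l,k_l,I_l)$, with intervals beyond $s$, that nearly attains $\Gamma_n(Q_su_i)$. Multiply the coefficients of the first by $1-\sum_lc_l$ and join the two. Since $E_su_i\to0$ and $Q_sx$ is small, we obtain
\[
\liminf_i\bigl(\Phi_n(x+u_i)-\Phi_n(x)-\Gamma_n(u_i)\bigr)\ge0 .
\]
By Lemma \ref{absorbed}(1) we may sum over $n$, and \eqref{ekeland} gives
\begin{equation}\label{gain}
\limsup\Gamma(u_i)\le\tfrac14\limsup\|u_i\|.
\end{equation}

Let $v_j$ be $(K,1/j)$-averages of $(u_i)$ with successive index sets. We claim that
\begin{equation}\label{half}
\limsup\|v_j\|\le\tfrac12\limsup\|u_i\|+3\theta_K .
\end{equation}
Write $v=\sum a_iu_i$ for $v_j$; below, $o(1)$ refers to $j\to\infty$ with $n$ fixed. Replacing $u_i$ by $P_{J_i}u_i$ changes $v$ by $o(1)$ and does not increase $p_n(u_i)$, $q_n(u_i)$ or $\Gamma_n(u_i)$. So assume that $u_i$ is supported in $J_i$. Since $\max a_i=o(1)$, we have $p_0(v)=o(1)$. For $g\in\cT_n$, the indices with $J_i\cap S(g)\ne\emptyset$ have total coefficient $o(1)$. Lemma \ref{pieces} therefore gives
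\[
q_n(v)\le\sum a_ip_n(u_i)+o(1).
\]
In the same way, using the set of depths of the terms in place of $S(g)$,
\[
\|v\|_{\cR_n}\le2\sum a_iq_n(u_i)+o(1),\qquad\|v\|_{n,K}\le\sum a_iq_n(u_i)+o(1).
\]
In a system for $\Phi_n(v)$, the terms with $k_l\le K$ contribute at most $\|v\|_{n,K}$. The others have $c_l\le\theta_K$ and contribute at most
\[
\sum_ia_i\Bigl(\Gamma_n(u_i)+\Phi_n(x)\sum_{l:\,I_l\cap J_i\ne\emptyset}c_l\Bigr)\le\sum_ia_i\Gamma_n(u_i)+\theta_K\Phi_n(x)+o(1),
\]
because each $I_l$ meets at most two intervals $J_i$ that it does not contain. Multiply these estimates by the coefficients in \eqref{norm} and add. By Lemma \ref{absorbed}(1) and $\kappa_{n+1}\le\kappa_n/32$,
\[
\|v\|\le\sum a_i\bigl(\tfrac14\|u_i\|+\Gamma(u_i)\bigr)+\theta_K\Phi(x)+o(1).
\]
With \eqref{gain} and $\Phi(x)\le3$, this proves \eqref{half}.

The sequence $(v_j)$ is again $\tau$-null and lies in $C-x$. After $K$ repetitions the upper limit of the norms is at most $6\cdot2^{-K}+6\theta_K<13\theta_K$. Each repetition raises the Schreier order of the index sets by $K+1$.
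\end{proof}

\section{Small perturbations with large variation}

Throughout this section $C$ has no extreme point and $x\in C$ is fixed. A \emph{density} is a non-negative random variable of mean one. Densities carry the weak topology of $L^1$.

\begin{lem}\label{mart}
There are $n$, a rational $\delta>0$ and a random variable $\xi:(\Omega,\mathbb P)\to\overline C$ such that $d_n(\xi)>2\delta$ everywhere, $T\phi:=\mathbb E(\phi\xi)\in C$ for every density $\phi$, and $T1=x$.
\end{lem}

\begin{proof}
Expectations are taken coordinatewise. Note that the Borel subsets of $X$ are $\tau$-Borel in $\Xi$. Choose a universally measurable $e:C\to X\setminus\{0\}$ with $y\pm e(y)\in C$, and independent random signs $r_\alpha$ indexed by the countable ordinals. Put $\xi_0=x$ and $\xi_{\alpha+1}=\xi_\alpha+r_\alpha e(\xi_\alpha)$. At limit ordinals take the almost sure $\tau$-limit of the martingale along a cofinal sequence. Continue as long as $\xi_\alpha\in C$ almost surely.

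The expectation of a strictly convex $\tau$-continuous function of $\xi_\alpha$ increases strictly with $\alpha$. So the process stops at a countable limit ordinal $\beta$, where $\xi=\xi_\beta$ is outside $C$ with positive probability. Keep only the signs preceding $\beta$. If $\phi$ depends on the signs preceding some $\alpha<\beta$, then $T\phi=\mathbb E(\phi\xi_\alpha)\in C$. Such densities are norm dense among all densities, and $\|T\phi-T\psi\|\le3\|\phi-\psi\|_{L^1}$. So $T\phi\in C$ for every density.

On the event $\{\xi\in X\}$ the variable $\xi$ is Bochner integrable and all its averages lie in $C$. Hence it lies in $C$ almost surely on that event. By Lemma \ref{defect}, some $d_n(\xi)$ is bounded away from zero on an event $\Omega'$ of probability $a>0$. Condition on $\Omega'$ and replace $\xi$ by $a\xi+\mathbb E(1_{\Omega\setminus\Omega'}\xi)$. The added vector is in $X$, so all the requirements hold.
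\end{proof}

Fix these objects and put $\gamma=\delta/100$.

\begin{lem}\label{control}
There is a random positive measure $z$ on $\Delta$, of bounded mass, such that almost surely, for all $s\le s'$, some $f\in\cP_n$ of depth at least $s'$ satisfies
\begin{equation}\label{witness}
|f^H(\xi)-2\delta|<z(H)+\gamma\qquad(H\in\cF_s).
\end{equation}
\end{lem}

\begin{proof}
For a fixed value of $\xi$, choose $f_i\in\cP_n$ with $\dep f_i\to\infty$ and $f_i^\emptyset(\xi)=2\delta$. Lemma \ref{absorbed}(2), with $\eps=\gamma/2$, provides measures whose masses are bounded independently of $\xi$. Any weak$^*$ cluster point of these is a suitable $z$. The suitable pairs $(\xi,z)$ form a $G_\delta$ set, so the Jankov--von Neumann theorem applies.
\end{proof}

Put $z_\phi=\mathbb E(\phi z)$ and $\bar z=\mathbb Ez$. The maps $\phi\mapsto z_\phi(H)$ are weakly continuous, and $T$ is continuous from the weak topology to $\tau$.

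\begin{dfn}
A \emph{test} is a triple $(s,\rho,\eps)$, where $s\ge1$, $\rho$ is a finite positive measure on $\Delta$, and $\eps>0$. Tests are directed by increasing $s$ and $\rho$ and decreasing $\eps$. A string $G$, in particular a single packet, \emph{passes} the test if $\dep G\ge s$ and $\int G^*d\rho<\eps$.

Let $\cM$ be a set of pairs $(y,G)$, with $y\in C$, such that the sums of the strings $G$ form a bounded class. Let $\eta\in\overline C$, let $\zeta$ be a finite positive measure and let $v\in\mathbb R$. We say that $\cM$ \emph{approaches $(\eta,\zeta,v)$ with error $\beta$} if, for every $\tau$-neighbourhood $O$ of $\eta$ and every test, there is $(y,G)\in\cM$ such that $y\in O$, $G$ passes the test, and
\[
|G^H(y)-v|<\zeta(H)+\beta\qquad(H\in\cF_s).
\]
A set of pairs $(\psi,f)$ of densities and packets is \emph{available at $\phi$ with error $\beta$} if, for every weak neighbourhood $U$ of $\phi$, the pairs $(T\psi,f)$ with $\psi\in U$ approach $(T\phi,z_\phi,\delta)$ with error $\beta$.
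\end{dfn}

An approaching set remains so if we keep only the pairs with $y$ in a given neighbourhood of $\eta$ and with $G$ passing a given test.

\begin{lem}\label{select}
Let $\cM_l$, $l=1,2,\dots$, approach $(\eta_l,\zeta_l,v_l)$ with error $\beta$, the triples being taken from a fixed finite set, and let $\eps_l>0$. Both $\cM_l$ and $\eps_l$ may depend on the earlier choices. Given a test $(s,\rho,\eps)$, one can choose $(y_l,G_l)\in\cM_l$ successively, and replace each $G_l$ by a shift, so that:
\begin{enumerate}
\item the strings are successive, have depth at least $s$, and satisfy $\sum_l\int G_l^*d\rho<\eps$;
\item the sets $\{G_l^*>\eps_l\}$ are pairwise disjoint;
\item for every finite convex combination $y=\sum_{l\in F}a_ly_l$ and every $H\in\cF_s$,
\[
\Bigl|\sum_{l\in F}G_l^H(y)-\sum_{l\in F}a_lv_l\Bigr|<\sum_{l\in F}a_l\zeta_l(H)+\beta+2\gamma .
\]
\end{enumerate}
\end{lem}

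\begin{proof}
At stage $l$ use a test whose first entry $s_l\ge s$ lies beyond the depths and supports of all earlier packets. Make it so fine that $\int G_l^*d\rho<2^{-l}\eps$ and that $\{G_l^*>\eps_l\}$ has measure less than $2^{-l}\gamma$ for each of the finitely many $\zeta_k$. By Lemma \ref{absorbed}(3), we can also ensure that all $G_l^H$ are less than $2^{-l}\gamma$ in modulus at every $\eta_k$ and at $y_1,\dots,y_{l-1}$. Take $y_l$ so close to $\eta_l$ that $|G_k^H(y_l)|<2^{-k}\gamma$ for all $k<l$ and all $H$.

Now shift $G_l$ by $H_l=\bigcup_{k<l}\{G_k^*>\eps_k\}\in\cF_{s_l}$. Then (1) and (2) hold. Since $\zeta_l(H_l)<\gamma$, we have $|G_l^H(y_l)-v_l|<\zeta_l(H)+\beta+\gamma$ for $H\in\cF_s$. The cross terms in (3) contribute less than $\gamma$.
\end{proof}

\begin{lem}\label{basic}
For every $m_0$, the pairs $(\psi,g)$, where $g\in\cT_n$ and the weight of $g$ is a root exceeding $m_0$, are available at every density $\phi$ with error $4\gamma$.
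\end{lem}

\begin{proof}
Fix a weak neighbourhood $U$ of $\phi$ and a test $(s,\rho,\eps)$. Partition $\Omega$, modulo null sets, into events $\Omega_1,\dots,\Omega_L$ of positive probability, and put $a_l=\mathbb E(1_{\Omega_l}\phi)$. Choose the partition so that $U$ contains every density with the same integrals $a_l$, and so that $z(H)$ oscillates by less than $\gamma$ on each $\Omega_l$ for $H\in\cF_s$. Choose a value $(\eta_l,\zeta_l)$ of $(\xi,z)$ on $\Omega_l$ for which Lemma \ref{control} holds and $\eta_l$ lies in the $\tau$-support of the law of $\xi$ on $\Omega_l$. Fix a root $m>\max(m_0,L)$.

Let $\cM_l$ consist of the pairs $(T\psi,\alpha)$, where $\psi$ is a density carried by $\Omega_l$ and $\alpha$ is an $m$-mean over $\cP_n$. We claim that $\cM_l$ approaches $(\eta_l,\zeta_l,\delta)$ with error $\gamma$. Given a test $(s',\rho',\eps')$, choose $f_1<f_2<\cdots$ of depth at least $s'$ satisfying \eqref{witness} at $(\eta_l,\zeta_l)$ for $H\in\cF_{s'}$. The vectors $(f_i^H)_{H\in\cF_{s'}}$ are bounded in the Hilbert space $L^2(\rho')^{\cF_{s'}}$. Pass to a weakly convergent subsequence whose differences from the limit are almost orthogonal. For a suitable $r\ge m$, every arithmetic mean of $r$ distinct terms is then as close to the limit as we please.

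Take $r$ terms of depth at least $2r$. Next take $\psi$ carried by $\Omega_l$, with $T\psi$ in the prescribed neighbourhood of $\eta_l$ and so close to $\eta_l$ that these terms satisfy \eqref{witness} at $(T\psi,\zeta_l)$. Since $T\psi\in X$, there are $r$ later terms whose members are all less than $\gamma$ in modulus at $T\psi$. Let $\alpha$ be half the difference of the two arithmetic means, with depth lowered to $s'$. It passes the test, and $|\alpha^H(T\psi)-\delta|<\zeta_l(H)+\gamma$. This proves the claim.

Apply Lemma \ref{select} with $\eps_l=2^{-l}$ and the test $(\max(s,m),\rho,\eps)$. The pair $(\sum a_l\psi_l,\sum\alpha_l)$ is as required.
\end{proof}

A clopen set $D$ \emph{covers} the density $\phi$ if there is $\Lambda$ such that
\begin{equation}\label{cover}
z_\psi(H)\le\Lambda\bar z(H)+2\gamma
\end{equation}
for all clopen $H\subset\Delta\setminus D$ and all densities $\psi$ in some weak neighbourhood of $\phi$. Thus $\Delta$ covers every density.

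A \emph{square of size $m$} at $\phi$ consists of $m$ rows of densities $\phi=\psi_{l,0},\psi_{l,1},\dots,\psi_{l,m}$. Its $m^2$ \emph{steps} $T\psi_{l,i}-T\psi_{l,i-1}$ are ordered row by row, and its \emph{end} is $\psi=\frac1m\sum_l\psi_{l,m}$. So $T\psi-T\phi$ is $1/m$ times the sum of the steps. Put
\[
\|w\|_{(m)}=\sup_{I_1<\dots<I_m}\sum_j\|P_{I_j}w\|.
\]

\begin{lem}\label{square}
Let $D$ cover $\phi$ and let $m$ be a weight. Let $\cQ$ be a bounded class, closed under shifts, whose members are at most $A$ in modulus. Suppose that a rule prescribes for each step of a square, in terms of the earlier steps, a set of pairs $(\psi,f)$ with $f\in\cQ$ which is available with error $\beta$ at the density where the step starts.

Then the following pairs $(\psi,g)$ are available at $\phi$ with error $\beta+6\gamma$: $\psi$ is the end of a square of size $m$ obeying the rule, $\|T\psi-T\phi\|_{(m)}\le13$, $g$ has weight $m$ over $\cQ$, and $g^*\le(A+2)/m$ off $D$.
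\end{lem}

\begin{proof}
We first construct one row. Fix a test with $s\ge m$ and a weakly open neighbourhood $U$ of $\phi$. Shrink $U$ so that on it \eqref{cover} holds and $z_\psi(H)<z_\phi(H)+\gamma$ for $H\in\cF_s$. Put $\psi_0=\phi$. Following the rule, choose $(\psi_i,f_i)$, $1\le i\le m$, with $\psi_i\in U$ and $f_1<\dots<f_m$, so that each $f_i$ passes the test and $\Lambda\bar z\{f_i^*>1/m\}<\gamma/m$. Shift $f_i$, when it is chosen, by
\[
H_i=\bigcup_{j<i}\{f_j^*>1/m\}\setminus D .
\]
By \eqref{cover}, $z_{\psi_{i-1}}(H_i)\le3\gamma$. So the choice can be made with
\[
|f_i^H(T\psi_i)-\delta|<z_\phi(H)+\beta+4\gamma\qquad(H\in\cF_s).
\]
This is a weakly open condition on $\psi_i$, and we require it of all later densities of the row. Then $\alpha=\frac1m\sum f_i$ satisfies the same inequality at $T\psi_m$ and passes the test. Off $D$ at most one $f_i^*$ exceeds $1/m$, so $\alpha^*\le(A+1)/m$ there.

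Now choose $m$ rows by Lemma \ref{select}, with $\eps_l=2^{-m}$ and with final densities in a given convex neighbourhood of $\phi$. The sum $g$ of their means has the required properties. We can arrange that the vectors $T\psi_{l,m}-T\phi$ are within $1/m$ of vectors of norm at most $6$ supported in successive intervals. Two families of $m$ successive intervals have at most $2m$ intersecting pairs. Hence $\|T\psi-T\phi\|_{(m)}\le12+1$.
\end{proof}

\begin{lem}\label{typed}
Let $D$ cover $\phi$ and let $m$ be a sufficiently large weight. The following pairs $(\psi,g)$ are available at $\phi$ with error $20\gamma$: $g\in\cT_{n+1}$ has weight $m$, $g^*\le m^{-1/2}$ off $D$, and $w=T\psi-T\phi$ satisfies
\begin{enumerate}
\item[(a)] $\|w\|_{(m)}\le13$;
\item[(b)] $|h^H(w)|\le25/(\kappa_\nu m)$ whenever $\nu\le m$, $h\in\cA_{\nu,m-3}\cup\cR_\nu$, and all terms of $h$ have weight greater than $m$.
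\end{enumerate}
\end{lem}

\begin{proof}
At any density $\phi'$, apply Lemma \ref{select} to the pairs of Lemma \ref{basic}, with $\eps_l=2^{-l}$, increasing roots, and $T\psi_l\to T\phi'$ in $\tau$. The $l$-th packet has depth at least $l$, and a coded sequence contains only one root. So the sum of the packets indexed by a set of $\cS_m$ is in $\cA_{n,m}$. Hence, for any $\eps>0$, the pairs $(\psi,f)$ such that $f\in\cA_{n,m}$ and $T\psi-T\phi'$ is an $(m-1,\eps)$-average of vectors of $C-C$ are available at $\phi'$ with error $6\gamma$. Use them as the steps in Lemma \ref{square}. By tameness the bound $A$ does not depend on $m$. This gives everything except (b).

For $h$ as in (b), the union $S$ of the sets $S(g_i)$ belonging to its terms is in $\cS_{m-1}$. The weights are at least $m^4$. By Lemma \ref{pieces}, $|h^H(u)|\le4m^{-2}p_\nu(u)\le24m^{-2}/\kappa_\nu$ if $\|u\|\le6$ and $u$ is supported in an interval disjoint from $S$. In each step the remaining vectors have total coefficient less than $\eps$. Only finitely many bounded classes are involved. So, for $\eps$ small, $h^H$ is at most $25m^{-2}/\kappa_\nu$ in modulus on every step, and (b) follows.
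\end{proof}

\begin{lem}\label{small}
Consider the coded sequences $(m_l,w_l)_{l\le N}$ with $m_1\ge N$, where the $w_l$ are successive blocks from a fixed absorbed set and satisfy \textup{(a)} and \textup{(b)} for $m=m_l$ with doubled constants. Then $w=\frac1N\sum w_l$ tends to zero in norm as $N\to\infty$, uniformly over these sequences.
\end{lem}

\begin{proof}
By Lemma \ref{absorbed}(1) it suffices to treat each $p_\nu$ and $q_\nu$. Clearly $p_0(w)\to0$. Suppose that $p_\nu(w)\to0$. Implied constants below may depend on $\nu$.

Fix $k$ and $M$, and let all terms of $h\in\cA_{\nu,k}\cup\cR_\nu$ have weight greater than $M$. Consider $h^H(w_l)$ for large $N$. By (a) and Lemma \ref{pieces}, a term of weight $m<m_l$ contributes $O(m^{-1/2})$, so these terms together contribute $O(M^{-1/2})$. By (b), the terms of weight greater than $m_l$ together contribute $O(1/N)$. A term of weight $m_l$ contributes $O(1)$. If $h\in\cA_{\nu,k}$, such a term exists for at most $k$ values of $l$. If $h\in\cR_\nu$, it annihilates $w_l$ unless $w_l$ is the first entry at which the two coded sequences differ. An interval $I$ cuts at most two of the blocks. Therefore
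\[
|h^H(P_Iw)|\le O(M^{-1/2})+o(1),
\]
uniformly in $h$, $H$ and $I$.

The members of a packet of $\cT_\nu$ of weight at most $M$ are bounded at $P_Iw$ by $Mp_\nu(w)$. Letting $N\to\infty$ and then $M\to\infty$, we get $q_\nu(w)\to0$. In a general $h$, the terms of weight at most $M$ contribute at most $2Mq_\nu(w)$. Hence $\|w\|_{\cR_\nu}\to0$, and $\|w\|_{\nu,k}\to0$ for each $k$.

Finally consider a system $(c_j,k_j,I_j)$ for $\Phi_\nu(w)$. Its terms with $k_j\le k$ contribute at most $\|w\|_{\nu,k}$. Write $w_l=\mu_l+e_l$, both supported in the interval spanned by $\supp w_l$, with $\|e_l\|\le\eps$ and $|\mu_l|_1\le L(\eps)$. Counting the blocks that each $I_j$ contains or cuts, we see that the terms with $k_j>k$ contribute at most
\[
O(\eps)+O\bigl(L(\eps)(\theta_k+2/N)\bigr).
\]
Let $N\to\infty$, then $k\to\infty$, then $\eps\to0$. This gives $p_{\nu+1}(w)\to0$.
\end{proof}

We record the outcome in countably many closed sets. Their definition depends on $C$, but not on $x$ or on the objects of Lemma \ref{mart}.

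\begin{dfn}\label{sets}
Fix a countable base of the norm topology of $C$. Let $\pi=(\nu,\delta',B,N,V,D,\cH)$ consist of positive integers $\nu,B,N$, a rational $\delta'>0$, a basic open set $V$, a clopen set $D$, and a finite family $\cH$ of clopen sets. A pair $(y,G)$ has \emph{type $\pi$} if $y\in V$, $G=(g_l)_{l\le N}$ is a string in $\cT_\nu$ whose weights $m_l$ are those of a coded sequence, $\cH\subset\cF_{\dep G}$, and
\begin{enumerate}
\item[(i)] the sets $\{g_l^*>m_l^{-1/2}\}$ are pairwise disjoint subsets of $D$;
\item[(ii)] $\sum_l|g_l^\emptyset(y)|>\delta'/2$;
\item[(iii)] $\sum_l|g_l^\emptyset(u)|\le3\sum_l|g_l^H(u)|+B\|u\|$ for all $u\in X$ and $H\in\cH$.
\end{enumerate}
Let $Z(\pi)$ be the set of $\eta\in\overline C$ such that, for every $\tau$-neighbourhood $O$ of $\eta$ and every test $(s,\rho,\eps)$, some pair of type $\pi$ has $y\in O$, $m_1\ge s$, and $G$ passing the test. This set is $\tau$-closed.
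\end{dfn}

\begin{prop}\label{key}
There is $B$ with the following property. If $D$ covers $\phi$, $T\phi\in V$, and $z_\phi(H)\le2\gamma$ for all $H\in\cH$, then $T\phi\in Z(n+1,\delta,B,N,V,D,\cH)$ for all large $N$.
\end{prop}

\begin{proof}
Fix $N$, a convex $\tau$-neighbourhood $O$ of $T\phi$, and a test. Increase its entry $s$ so that $s\ge N$, $\cH\subset\cF_s$ and $q_{n+1}(Q_sT\phi)<\gamma$. Choose a large root $m_1\ge s$. Apply Lemma \ref{select} with $\eps_l=m_l^{-1/2}$ to the pairs $(T\psi_l,g_l)$ of weight $m_l$ from Lemma \ref{typed}, with $T\psi_l\in O$.

After each choice, take a rational block $w_l$ which is a small perturbation, in variation, of an interval projection of $T\psi_l-T\phi$. Then put $m_{l+1}=\sigma(m_1,w_1,\dots,m_l,w_l)$. Since $T\psi_l$ may be taken arbitrarily $\tau$-close to $T\phi$, the $w_l$ can be made successive and as close in norm to $T\psi_l-T\phi$ as we please. Thus Lemma \ref{small} applies. It shows that $y=\frac1N\sum T\psi_l$ lies in $V\cap O$ when $N$ is large, independently of $O$ and of the test.

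Property (i) is clear, and (ii) follows from Lemma \ref{select}(3). Applied to a single index, the same inequality lets us arrange that $|g_l^H(w_l)-\delta|<26\gamma$ for $H\in\cH\cup\{\emptyset\}$. So these numbers lie in $[\delta/2,3\delta/2]$. Since $C\subset\cB$, we have $\pm cw_l\in\cB_{n+1}$ for $c=\kappa_{n+1}/28$. For $H\in\cH$ and every choice of signs, $\sum_l[g_l,H,\pm cw_l]$ belongs to $\cR_{n+1}$. Hence
\[
\sum_l\bigl|g_l^\emptyset(w_l)g_l^H(u)-g_l^H(w_l)g_l^\emptyset(u)\bigr|\le\frac{\|u\|}{c\kappa_{n+2}} .
\]
This gives (iii) for any integer $B\ge2/(c\delta\kappa_{n+2})$.
\end{proof}

\begin{lem}\label{split}
Suppose that $x$ satisfies \eqref{ekeland}. Let $V$ be a norm neighbourhood of $x$ in $C$, let $U$ be a weak neighbourhood of the density $1$, and let $\eps>0$. Then $1$ is a finite convex combination, with rational coefficients, of densities $\phi_b\in U$ such that $T\phi_b\in V$ and $\phi_b$ is covered by a set $D_b$ with $\bar z(D_b)<\eps$.
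\end{lem}

\begin{proof}
For clopen $D$ and $\Lambda\in\mathbb N$, let $\Omega(D,\Lambda)$ be the event that $z(H)\le\Lambda\bar z(H)+\gamma$ for all clopen $H\subset\Delta\setminus D$. It increases with $D$ and $\Lambda$. For each $\eps'>0$, the Lebesgue decomposition of $z$ with respect to $\bar z$ shows that the countably many events with $\bar z(D)<\eps'$ exhaust $\Omega$. Call a density \emph{$\eps'$-good} if it is carried by one of them. Working on each set of a fine partition, as in Lemma \ref{basic}, we find $\eps'$-good densities in every weak neighbourhood of $1$.

In a given convex weak neighbourhood of $1$, choose $2^{-i}\eps$-good densities $\psi_i$ with $T\psi_i\to x$ in $\tau$. Their finite convex combinations are $\eps$-good. By Proposition \ref{averages}, some of these have images arbitrarily close to $x$ in norm.

Choose smaller neighbourhoods $U'$ and $V'$ and a small rational $a>0$ with this property: if $\psi\in U'$ is $\eps$-good and $T\psi\in V'$, then every density within $4a$ of $\psi$ in $L^1$ has the properties required of $\phi_b$. For the covering it suffices that $4a\sup z(\Delta)<\gamma$. By Mazur's theorem there is a rational convex combination $\bar\psi=\sum\lambda_b\psi_b$ of such $\psi_b$ with $\|\bar\psi-1\|_{L^1}<a^2$.

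Put $\psi_b'=\psi_b/\max(1,\bar\psi)$, so that $\sum\lambda_b\psi_b'\le1$. The indices with $\mathbb E\psi_b'>1-a$ have total coefficient $\lambda>1-a$. Keep only these, and put
\[
\psi_b''=\lambda(1-a)\frac{\psi_b'}{\mathbb E\psi_b'},\qquad\phi_b=\psi_b''+\Bigl(1-\sum_{b'}\frac{\lambda_{b'}}{\lambda}\psi_{b'}''\Bigr).
\]
The bracket is non-negative, each $\phi_b$ is a density, and $\sum(\lambda_b/\lambda)\phi_b=1$. Both $\phi_b$ and $\psi_b$ dominate $\psi_b''$, so $\|\phi_b-\psi_b\|_{L^1}\le4a$.
\end{proof}

\section{The main theorems}

\begin{thm}\label{extreme}
Every non-empty convex subset $C$ of $\cB$ which is closed in $X$ has an extreme point.
\end{thm}

\begin{proof}
Suppose not. Apply Lemma \ref{point} to all finite rational convex combinations $\sum\lambda_bZ(\pi_b)$ of the sets of Definition \ref{sets}. These are countably many $\tau$-compact sets. For the resulting point $x$, Section 3 provides $n$, $\delta$, $\gamma$, $z$ and $B$. Let $R$ be any positive integer. We shall bound $R$ in terms of $n$ and $\delta$, which is absurd.

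\smallskip
\textit{Step 1: nested neighbourhoods.} Let $V_1$ be a basic neighbourhood of $x$ whose points are within $\gamma/B$ of $x$. Suppose that $j\le R$ and that we have chosen $V_j$ and, for $i<j$, finitely many clopen sets $D_{i,b}$ with $\bar z(D_{i,b})<\gamma/R$. Let $\cH_j$ consist of the unions $\bigcup_{i<j}D_{i,b_i}$. Each of them has $\bar z$-measure less than $\gamma$.

Apply Lemma \ref{split} with $V_j$, with $\eps=\gamma/R$, and with $U$ defined by $z_\phi(H)<2\gamma$ for $H\in\cH_j$. Together with Proposition \ref{key}, it gives sets $D_{j,b}$, an integer $N_j$ and rational coefficients such that
\[
x\in\sum_b\lambda_{j,b}Z(\pi_{j,b}),\qquad\pi_{j,b}=(n+1,\delta,B,N_j,V_j,D_{j,b},\cH_j).
\]
By the choice of $x$, it has a basic neighbourhood
\begin{equation}\label{nested}
V_{j+1}\subset\sum_b\lambda_{j,b}Z(\pi_{j,b}).
\end{equation}
For $\bb=(b_1,\dots,b_R)$ put $\lambda_\bb=\prod_j\lambda_{j,b_j}$. Put $\ell=N_1+\dots+N_R$.

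\smallskip
\textit{Step 2: piling up.} Fix an open $\tau$-neighbourhood $O$ of $x$ and a test $(s,\rho,\eps)$. We may assume that $\|Q_sx\|<\gamma/B$. By \eqref{nested}, $x$ is a convex combination of points of the sets $Z(\pi_{R,b})$. Replace each of these by a $\tau$-close point of $V_R$ which, with some string, forms a pair of type $\pi_{R,b}$. Decompose each new point by \eqref{nested} with $j=R-1$, and continue down to $j=1$.

We obtain points $y_\bb\in V_1$ and strings $G_{R,\bb},\dots,G_{1,\bb}$, where $G_{j,\bb}$ depends only on $b_j,\dots,b_R$. We choose the strings successive in this order, with increasing weights that are at least $s$, and passing the test $(s,\rho,\eps/R)$. The left side of (ii) is a convex $\tau$-continuous function of $y$. So, if the replacements are close enough, then $\sum\lambda_\bb y_\bb\in O$ and
\[
\sum_\bb\lambda_\bb\sum_{g\in G_{j,\bb}}|g^\emptyset(y_\bb)|>\delta/2\qquad(1\le j\le R).
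\]
Now shift $G_{j,\bb}$ by $\bigcup_{i<j}D_{i,b_i}\in\cH_j$. Apply (iii) to $u=Q_sy_\bb$, whose norm is at most $2\gamma/B$. It shows that after the shifts the last sum is still at least $(\delta/2-2\gamma)/3>\delta/7$.

Change the signs of the packets so that $g^\emptyset(y_\bb)\ge0$, and join the $R$ strings into one string $G_\bb$ of length $\ell$. It passes the given test, and
\begin{equation}\label{large}
\sum_\bb\lambda_\bb G_\bb^\emptyset(y_\bb)\ge R\delta/7 .
\end{equation}
For a term $g$ of weight $m$ coming from $G_{j,\bb}$, the set $\{g^*>m^{-1/2}\}$ lies in $D_{j,b_j}\setminus\bigcup_{i<j}D_{i,b_i}$. By (i), these $\ell$ sets are pairwise disjoint. In particular $G_\bb$ is nearly disjoint.

\smallskip
\textit{Step 3: averaging.} The sums of strings of length $\ell$ in $\cT_{n+1}$ form a tame bounded class. Attach to $(y_\bb,G_\bb)$ the measure given by Lemma \ref{absorbed}(2) with $\eps=\gamma$, and the number $G_\bb^\emptyset(y_\bb)$. As $O$ and the test become finer, the points, measures and numbers form a net in a compact space. Let $(\eta_\bb,\zeta_\bb,v_\bb)_\bb$ be a cluster point. Then
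\[
\sum\lambda_\bb\eta_\bb=x,\qquad\sum\lambda_\bb v_\bb\ge R\delta/7 .
\]
For each $\bb$, the pairs $(y_\bb,G_\bb)$ approach $(\eta_\bb,\zeta_\bb,v_\bb)$ with error $2\gamma$, even if all weights are required to exceed a given number.

Let $\bb(l)$ be a sequence of period $d$ in which each $\bb$ has frequency $\lambda_\bb$. Apply Lemma \ref{select} along this sequence, with $\eps_l=2^{-\ell l}$ and $s\ge\ell d$. Choose the pairs $(y_l,G_l)$ so that the weights increase throughout, $y_l-\eta_{\bb(l)}\to0$ in $\tau$, and $|G_l^H(x)|<2^{-l}\gamma$ for all $H$. Let $x+u_i$ be the arithmetic mean of the $y_l$ in the $i$-th period. Then $(u_i)$ is $\tau$-null and lies in $C-x$.

Fix $K\ge\max(2,\ell)$ and take $v=\sum_{i\in F}a_iu_i$ from Proposition \ref{averages}. Join the strings of the periods $i\in F$ into a string $G$. We claim that its sum is in $\cA_{n+1,k}$, where $k=K(K+1)+1$.
\begin{itemize}
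\item It is nearly disjoint. In the sequence of all packets of all the $G_l$, suppose that the $j$-th packet $g$ belongs to $G_l$, has weight $m$, and satisfies $g^*(t)>2^{-j}$. Then $G_l^*(t)>2^{-\ell l}$, which determines $l$, and $g^*(t)>m^{-1/2}$, which determines $g$ within $G_l$.
\item The $\ell d$ depths in the $i$-th period form a set of $\cS_1$ with minimum at least $i$. So the depths in $G$ form a set of $\cS_k$.
\item The weights in $G$ come from coded sequences of length at most $\ell\le k$ with distinct roots. Any coded sequence shares weights with at most one of these.
\end{itemize}
By Lemma \ref{select}(3), $G^\emptyset(v)\ge R\delta/7-5\gamma$. Since $k\le K^3$, we have $\theta_k\ge\theta_K/3$. Therefore
\[
13\theta_K\ge\|v\|\ge\kappa_{n+2}\theta_k\|v\|_{n+1,k}\ge\tfrac13\kappa_{n+2}\theta_K(R\delta/7-5\gamma).
\]
Thus $R\delta/7\le5\gamma+39/\kappa_{n+2}$, which is the promised bound.
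\end{proof}

\begin{thm}\label{space}
There is a separable Banach space that has the KMP and contains a bounded $\delta$-tree. In particular it fails the RNP.
\end{thm}

\begin{proof}
Let $Y$ be the space given by the interpolation lemma for $W\subset X$. It is separable, being a subspace of an $\ell_2$-sum of renormings of $X$. As $W\subset B_Y$ and $\iota$ is bounded, the tree in $W$ is a bounded $\delta$-tree in $Y$ for some $\delta>0$.

Let $C\subset Y$ be non-empty, closed, bounded and convex. After scaling, $C$ lies in the open unit ball of $Y$, and so $C\subset\cB$. A point of the closure of $C$ in $X$ is $\iota^{**}y$ for some $y$ in the weak$^*$ closure of $C$ in $Y^{**}$. Then $y\in Y$, and hence $y\in C$. So $C$ is closed in $X$, and it has an extreme point by Theorem \ref{extreme}.
\end{proof}

\begin{thm}\label{ordinal}
The space $C(\omega^{\omega^\omega})$ contains a closed bounded absolutely convex set that has the KMP and fails the RNP. Hence the two properties are equivalent on the closed bounded convex subsets of $C(\alpha)$ if and only if $\alpha<\omega^{\omega^\omega}$.
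\end{thm}

\begin{proof}
Simplify Definition \ref{classes} by setting
\[
\cA_{n,k}=\cT_n,\qquad\cP_{n+1}=\cT_n\cup\cR_n,\qquad\Phi_n=q_n ,
\]
and define $X$ and $W$ as before. Now $p_n=\|\cdot\|_{\cP_n}$.

\smallskip
\textit{The new set $W$ has the KMP.} Sections 1 and 2 remain valid. In Proposition \ref{averages} the functions $\Gamma_n$ are no longer needed, since $\Phi_n(v)\le\sum a_iq_n(u_i)$. In Section 3, sums in $\cA_{n,k}$ with several terms were constructed only in Lemma \ref{typed}. We replace that lemma by a version with $g\in\cT_{n+2}$ and with (b) changed to
\begin{enumerate}
\item[(b$'$)] $|h^H(w)|=O(1/m)$ for every $h\in\cT_\nu$ of weight $m'>m$,
\end{enumerate}
where implied constants depend only on $\nu$.

To prove this version, apply Lemma \ref{square} with $D=\Delta$ to the pairs of Lemma \ref{basic}. For every weight $L$, it shows that the pairs $(\psi,f)$ with $f\in\cT_{n+1}$ and $\|T\psi-T\phi'\|_{(L)}\le13$ are available at every $\phi'$ with error $10\gamma$. Use these as steps in a second application of Lemma \ref{square}, which gives error $16\gamma$. Prescribe that the $i$-th step is within $m^{-2}$ of its projection $u_i$ on an interval $J_i$, with $J_1<J_2<\cdots$. Prescribe also that its parameter $L_i$ increases with $i$ and satisfies $L_i\ge(\max J_{i-1})^4$.

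Let $h$ be as in (b$'$). If $L_i\ge(m')^2$, Lemma \ref{pieces} gives $h^H(u_i)=O(m^{-2})$. Let $i_0$ be the last index with $L_{i_0}<(m')^2$, if there is one. Then $h^H(u_{i_0})=O(1)$. The earlier $u_i$ occupy at most $(m')^{1/2}$ coordinates. Only one of the groups in the proof of Lemma \ref{pieces} acts on each coordinate, so each contributes $O((m')^{-1/2})$. Thus $\sum_i|h^H(u_i)|=O(1)$, which proves (b$'$).

In Lemma \ref{small}, (b) was used only for the terms of weight greater than $m_l$. For a single packet (b$'$) does the same work. A packet of $\cR_\nu$ with $r$ terms has depth $s\ge r$ and vanishes on the blocks $w_l$ supported in $[1,s]$. The first remaining block contributes $O(1/N)$ to its value at $w$. For each later $l$, the choice of $\sigma$ gives $r<\max\supp w_{l-1}\le m_l^{1/2}$. So the terms of weight greater than $m_l$ contribute $O(m_l^{-1/2})=o(1)$ at $w_l$. Hence Lemma \ref{small} holds, and so does Proposition \ref{key}, with the levels raised by one.

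Steps 1 and 2 of Theorem \ref{extreme} therefore apply to any non-empty closed convex $C\subset W$ without extreme points. The strings $G_\bb$ are nearly disjoint, so $|G_\bb^\emptyset|\le A+1$, where $A$ bounds the members of $\cT_{n+2}$. Since $|y_\bb|_1\le1$, this contradicts \eqref{large} for large $R$.

\smallskip
\textit{The embedding.} For a packet of $\cP_n$, the union of the supports of its members is in $\cS_{3n}$. Indeed, each of the three operations (means, packets of a given weight, sums in $\cR_n$) raises the Schreier order by at most one.

Fix $n$ and consider the functions $h=P_If^H$ with $f\in\cP_n$. For each $i$, the components $P_{\{i\}}h$ form a bounded subset of a finite-dimensional space. Round them to a finite subset $\Lambda_i\ni0$ of that space, with uniform error at most $2^{-i-1}$, leaving zero unchanged. Let $K_n$ be the closure of the set of rounded sequences in $\prod_i\Lambda_i$. The support map $K_n\to\cS_{3n}$ is continuous and finite-to-one. So $K_n$ is a countable compact space of Cantor--Bendixson index at most $\omega^{3n}+1$. By the Mazurkiewicz--Sierpi\'nski theorem it is homeomorphic to an interval $[0,\beta_n]$ with $\beta_n<\omega^{\omega^\omega}$. Evaluation extends from the blocks to an operator $U_n:X\to C(K_n)$ with
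\[
\bigl|\,\|U_nu\|-p_n(u)\bigr|\le\tfrac12p_0(u).
\]
Thus $U=(\kappa_nU_n)_n$ maps $X$ boundedly into the $c_0$-sum of the spaces $C(K_n)$, which is isometric to a subspace of $C(\omega^{\omega^\omega})$.

We have $p_n(u)\le\|U_nu\|+\|U_0u\|$ and $q_n\le p_{n+1}$, and the series \eqref{norm} converges uniformly on $W-W$. Hence $U$ is injective and its inverse is uniformly continuous on $U(W)$. It follows that $U(W)$ is closed, has the KMP, and contains a $\delta$-tree.

Finally, $C(\alpha)$ contains $C(\omega^{\omega^\omega})$ if $\alpha\ge\omega^{\omega^\omega}$. Otherwise it embeds in some $C(\omega^{\omega^k})$ with $k$ finite, and the theorem of Pavlakos and Petrakis applies.
\end{proof}

\noindent\textbf{Problem.} Are the KMP and the RNP equivalent on the closed bounded convex subsets of $L^1$? This case, also singled out in \cite{PP}, is not decided here.

\end{document}
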